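\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title[A uniform obstruction to long chains in principal graphs]{Spectral gap, Galois conjugates and a uniform obstruction to long chains in principal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
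We prove that for every real number $I>4$ there is an $n_0$ such that every $n_0$-supertransitive subfactor with index in $(4,I]$ has principal graph $A_\infty$. The bound is uniform on the interval. It involves neither the degree of the index, nor the depth, nor the shape of the graph beyond its initial arm. More generally, the principal graph of an irreducible subfactor with index in $(4,I]$ is $A_\infty$ as soon as it contains a long chain of bivalent vertices anywhere. The main step is a spectral gap, independent of the length of the arm, which separates the index from its Galois conjugates. Whether $n_0$ can be chosen independently of $I$ is left open.
\end{abstract}

\maketitle

\section{Introduction}

The index $[M:N]$ of a subfactor was introduced by V.~F.~R.~Jones in \cite{J1}, where he showed that it lies in
$$\{4\cos^2(\pi/k)\mid k\ge 3\}\cup[4,\infty].$$
Below index $4$ the principal graphs are Dynkin diagrams, and the two infinite series $A_k$ and $D_{2k}$ among them have arbitrarily long arms. Above index $4$ the graph $A_\infty$, which belongs to the Temperley--Lieb standard invariant, occurs at every index. No other example with a long initial arm is known. A subfactor is called \emph{$r$-supertransitive} if its principal graph agrees with $A_\infty$ up to depth $r$. Jones asked in \cite{J2} whether, for every $r$, there is an $r$-supertransitive subfactor of index greater than $4$ that is not Temperley--Lieb.

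This question arises in every attempt at classification, because candidates for principal graphs come in infinite families obtained by lengthening the initial arm. The first example was the sequence $\Gamma_k$ in Haagerup's list \cite{H}. The graph $\Gamma_0$ was realized in \cite{AH}, and $\Gamma_1$ in \cite{BMPS}; the latter is $7$-supertransitive, which is still the record. M.~Asaeda \cite{A} excluded $\Gamma_k$ for $2\le k\le13$, using the theorem of \cite{ENO} that the index of a finite depth subfactor is a cyclotomic integer. Asaeda and S.~Yasuda \cite{AY} then excluded all $k\ge2$. F.~Calegari, S.~Morrison and N.~Snyder \cite{CMS} showed that the same obstruction leaves only finitely many graphs of norm greater than $2$ when an arm is attached to a fixed finite graph. Calegari and Z.~Guo \cite{CG} extended this to several arms.

In all of these results the rest of the graph is fixed, so that only boundedly many Galois conjugates of the index lie outside $[0,4]$. They do not apply when the rest of the graph varies with the arm or is infinite. Such families, known as weeds, have been removed one at a time in the classification up to index $5\frac14$ \cite{JMS,AMP}, with tools such as the triple point obstructions and principal graph stability \cite{BP}.

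In this paper we answer Jones's question in the negative on every bounded interval of indices. We prove in Theorem \ref{main} that
\begin{quote}
\emph{for every $I>4$ there is an $n_0$ such that an $n_0$-supertransitive subfactor with $4<[M:N]\le I$ has principal graph $A_\infty$.}
\end{quote}
Thus a single bound on the translation serves all weeds of index at most $I$. In Theorem \ref{chain} we obtain the same conclusion from a long chain of bivalent vertices located anywhere in the graph. This is a finite version of S.~Popa's theorem on graphs with an $A_\infty$ tail \cite{P}. In particular a finite graph has only finitely many subdivisions of norm greater than $2$ that are principal graphs of irreducible subfactors.

Uniformity over the interval is the main difficulty. Along a family such as $\Gamma_k$ the indices converge while their degrees tend to infinity, so a bound that depends on the number field of the index says nothing. We control the degree by analysis, in three steps.

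In Section 3 we show that a branch point at depth $n$ produces an almost invariant vector supported within depth $6n$. The argument uses the martingales of the categorical Poisson boundary \cite{NY1}. It plays the role that Ivanov's diameter bound \cite{Iv} has in the proof of the Bannai--Ito conjecture on distance-regular graphs \cite{BDKM}. In Section 4 we show that such a vector is incompatible with a second eigenvalue near the Perron--Frobenius eigenvalue. The idea of playing high multiplicity against small volume comes from Sarnak--Xue \cite{SX} and Bourgain--Gamburd \cite{BG}; the tools are the representations of \cite{PV,NY2}. In Section 5 this gap and Loxton's theorem, which was also used in \cite{CMS}, leave finitely many possible indices. We exclude these with the Frobenius--Schur indicators of \cite{NS}.

We do not obtain a bound independent of $I$, and we have not computed $n_0$.

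\section{Preliminaries}

We first collect the known results that we need.

\begin{theorem}[{\cite[Theorem 8.51]{ENO}}]\label{cyc}
The index of a finite depth subfactor is a cyclotomic integer.
\end{theorem}

\begin{theorem}[Loxton \cite{L}]\label{lox}
For every $I$ there is an $m$ such that a cyclotomic integer whose conjugates all have absolute value at most $I$ is a sum of at most $m$ roots of unity.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{NS}}]\label{ns}
Let $W$ be an object of a spherical fusion category $\CC$, and let $\nu_r(W)$ be the trace of the rotation on $\Hom(1,W^{\otimes r})$. Then
$$\nu_r(W)=\frac1{\dim\CC}\sum_Z d(Z)\,\dim\Hom_\CC(Z,W)\,\theta_Z^r .$$
Here $Z$ runs over the simple objects of the Drinfeld center, and the twists $\theta_Z$ are roots of unity. For $r=0$ the right side equals $d(W)$.
\end{theorem}

\begin{theorem}[\cite{NY2}]\label{ny}
Let $\CC$ be a rigid C$^*$-tensor category. The ind-objects $Z$ with a unitary half-braiding $c_Y\colon Y\otimes Z\to Z\otimes Y$ form a C$^*$-tensor category. For each of them, surrounding a vector by a loop labelled $Y$ defines a $*$-representation $\pi$ of the fusion algebra on the Hilbert space $\Hom(1,Z)$, with $\|\pi([Y])\|\le d(Y)$. The regular representation on $\ell^2(\Irr\CC)$ is of this form.
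\end{theorem}

\begin{theorem}[\cite{GHJ}]\label{norms}
The connected bipartite graphs of norm at most $2$ are the Dynkin and affine Dynkin diagrams of type ADE, together with $A_\infty$, $D_\infty$ and $A_{\infty,\infty}$. Every other one has norm greater than $2.006$.
\end{theorem}

We now fix the notation. Let $N\subset M$ be an irreducible subfactor of index $\delta^2\in(4,I]$, with $\delta=q+q^{-1}$ and $q>1$. Let $X={}_NL^2(M)_M$. We write $X^j$ for the alternating product of $j$ copies of $X$ and $\bar X$, and $V_j\subset X^j$ for the range of the Jones--Wenzl projection $f^{(j)}$. The shading is always the one required by the context. The dimension of $V_j$ is $d(V_j)=[j+1]$, where $[j]=(q^j-q^{-j})/(q-q^{-1})$. We write $\tr$ for the normalized trace, $\langle x,y\rangle=\tr(x^*y)$, $\|x\|$ for the associated norm and $\|x\|_\infty$ for the operator norm.

Assume that the principal graph is not $A_\infty$, and let $n$ be the first depth at which it differs from $A_\infty$. Then $V_j$ is irreducible for $j<n$, the bimodule $V_n$ is reducible, and
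\begin{equation}\label{vanish}
\Hom(1,V_{2l})=0\qquad(0<l<n).
\end{equation}
These statements hold for both shadings. In Sections 3 and 4 we assume that $n$ is large. The graph then has norm greater than $2$. Indeed, if it is finite its norm is $\delta$, and if it is infinite it is not on the list in Theorem \ref{norms}. Hence $\delta>2.006$, so $q\ge q_0$ for an absolute constant $q_0>1$.

\emph{All constants, including those implied by $O(\cdot)$ and $\asymp$, depend only on $I$.} The letters $c$ and $C$ denote positive constants that may change from line to line.

We use three standard facts on Temperley--Lieb bimodules; see \cite{KL}.

(a) We have $V_a\otimes V_b=\bigoplus_{k=0}^{\min(a,b)}V_{a+b-2k}$ and $[j+1]\asymp q^j$. A \emph{word} is a product $\Omega=V_{j_1}\cdots V_{j_r}$ with $r\le5$, and its length is $|\Omega|=\sum j_i$. It is a sum of copies of the $V_{|\Omega|-2k}$. Let $p_k(\Omega)$ be the fraction of $d(\Omega)$ carried by these copies. Then $p_0(\Omega)\ge c$ and $p_k(\Omega)\le C(k+1)^4q^{-2k}$.

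(b) Let $e=a+b-2k$ and $s=(a+b+e)/2$. Inserting $k$ nested cups gives a morphism $V_e\to V_a\otimes V_b$ of squared operator norm $\theta(a,b,e)/[e+1]\asymp q^k$, where
$$\theta(a,b,e)=\frac{[s+1]!\,[s-a]!\,[s-b]!\,[s-e]!}{[a]!\,[b]!\,[e]!}\asymp q^{s}.$$

(c) For any bimodule $U$ there is an orthogonal decomposition
$$\End(U\otimes V_j)\cong\Hom(\bar U\otimes U,V_j\otimes V_j)=\bigoplus_{l=0}^j\Hom(\bar U\otimes U,V_{2l}).$$
We call the $l$-th summand \emph{level $l$}. We write $\Pi_l$ for the projection onto it and $\Pi_{[a,b]}=\sum_{l=a}^b\Pi_l$. An element of level $l$ has the form $y=f^{(j)}(G\otimes1)f^{(j)}$, where $G\in\End(U\otimes V_l)$ is killed by every cap on its $2l$ right-hand strings. Its norm is given by
\begin{equation}\label{levelnorm}
\|y\|^2=\frac{\theta(j,j,2l)}{d(U)\,[2l+1]\,[j+1]}\,\Tr(G^*G).
\end{equation}
Operations made of Temperley--Lieb diagrams on the right of $U$ preserve levels. In particular, for $j\le j'$ the map $\iota(y)=f^{(j')}(y\otimes1)f^{(j')}$ from $\End(U\otimes V_j)$ to $\End(U\otimes V_{j'})$ preserves levels. By (b) and \eqref{levelnorm} it satisfies $\|\iota(y)\|\asymp\|y\|$.

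Finally, let $\CC$ be the category of $N$-$N$ bimodules generated by $X\otimes\bar X$. Its fusion algebra acts on $\ell^2(\Irr\CC)$ by left multiplication, and $\tau$ denotes the faithful trace given by the coefficient of $[1]$. Put
$$\Delta=\delta^{-2}[X\otimes\bar X],\qquad \NN(\eps)=\tau\bigl(\chi_{[1-\eps,1]}(\Delta)\bigr).$$
On $\ell^2(\Irr\CC)$ we have $0\le\Delta\le1$, and $\delta^2\Delta$ has integer entries.

\section{Almost invariant vectors on the principal graph}

In this section we bound $\NN(\eps)$ from below for a small $\eps$. The branch point enters only through the following lemma.

\begin{lemma}\label{flip}
Let $x\in\End(U\otimes V_n)$ commute with $1\otimes\End(V_n)$, and let $1\le p<n/2$. Then
$$\|\Pi_{[1,p]}x\|\le C\,\|\Pi_{[n-p,n]}x\|.$$
\end{lemma}

\begin{proof}
Every irreducible summand of $V_n\subset V_{n-1}\otimes X$ has dimension at least $[n]/\delta$. Subtracting its trace from a minimal projection and normalizing, we get $S=S^*\in\End(V_n)$ with $\tr S=0$, $\tr S^2=1$ and $\|S\|_\infty\le C$. By \eqref{vanish}, $S$ has level $n$, so it is killed by every cap. Join $S$ to its mirror image along $b>n$ consecutive strings. The result is an endomorphism of the irreducible bimodule $V_{2n-b}$, so it equals
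\begin{equation}\label{join}
\frac{[n+1]}{[2n-b+1]}\,f^{(2n-b)}.
\end{equation}

Let $y,y'\in\End(U\otimes V_n)$ have levels $i,i'$ with $i+i'<n$, and let $G,G'$ be as in (c). The product $yy'^*$ involves only levels at most $i+i'$. Its partial trace over $U$ is therefore a scalar, by \eqref{vanish}. Hence
$$\langle y',S^2y\rangle=\langle y',y\rangle .$$

In the diagram for $\langle y',SyS\rangle$, the projections $f^{(n)}$ are absorbed by the two copies of $S$. These copies are joined along $2n-i-i'>n$ consecutive strings, and we replace them by \eqref{join}. A diagram in $f^{(i+i')}$ contributes only if it joins no two strings of $G$ and no two strings of $G'$. So the value is $0$ if $i\ne i'$. If $i=i'$, the only surviving diagram consists of $i$ nested caps and $i$ nested cups. Its coefficient is $(-1)^i[i]!^2/[2i]!$, by \cite{FK}. Comparing with \eqref{levelnorm}, we find
$$\langle y',SyS\rangle=\kappa_i\langle y',y\rangle,\qquad \kappa_i=(-1)^i\prod_{k=1}^i\frac{[n-i+k]}{[n+1+k]} .$$
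In particular $|\kappa_i|\le q^{-2}$ for $i\ge1$.

Now take $y=\Pi_{[1,p]}x$. Since $x$ commutes with $S$, it is orthogonal to $S^2y-SyS$. The levels of $x$ below $n-p$ contribute
$$\sum_{i=1}^p(1-\kappa_i)\|\Pi_ix\|^2\ge c\|y\|^2$$
to this inner product. The remaining levels contribute at most $C\|y\|\,\|\Pi_{[n-p,n]}x\|$ in absolute value.
\end{proof}

A \emph{natural family} $f$ assigns to each $M$-$N$ bimodule $Y$ an element $f_Y\in\End(X\otimes Y)$, compatibly with all morphisms $1_X\otimes u$. Fix one with $\|f_Y\|_\infty\le1$ for all $Y$. For a bimodule $B$ put
$$(P_Bf)_Y=(\id\otimes\tr_B)(f_{Y\otimes B}).$$
This is again natural in $Y$. We have $P_BP_{B'}=P_{B\otimes B'}$, and $P_{B\oplus B'}$ is the average of $P_B$ and $P_{B'}$ weighted by dimension. Put
$$f^t=\frac1n\sum_{i=0}^{n-1}P_{V_{t+2i}}f .$$
Then $\|f^{t+2}-f^t\|_\infty\le2/n$. For $t\ge n$, the weights $p_k(V_jV_{t+2i})$ are independent of $i$ up to an exponentially small error, and $\sum_kkp_k=O(1)$. Therefore
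$$\|P_{V_j}f^t-f^{t+j}\|_\infty=O(1/n)\qquad(t\ge n,\ j\ge0).$$

For a word $\Omega$ with $|\Omega|\le3n$, define
$$x_\Omega=(f^{4n+1-|\Omega|})_\Omega\in\End(X\otimes\Omega),\qquad e(\Omega)=\|x_\Omega\|^2\in[0,1].$$
The conditional expectation of $x_{\Omega\Omega'}$ onto $\End(X\otimes\Omega)$ is $x_\Omega+O(1/n)$. Consequently
\begin{equation}\label{mart}
\|x_{\Omega\Omega'}-x_\Omega\otimes1\|^2=e(\Omega\Omega')-e(\Omega)+O(1/n).
\end{equation}
By naturality we also have $e(\Omega)=\sum_kp_k(\Omega)\,e(V_{|\Omega|-2k})+O(1/n)$.

Put $K=\lceil\sqrt n\,\rceil$ and
$$E(l)=\frac1K\sum_{i=0}^{K-1}e(V_{l+i}).$$
Then $0\le E\le1$ and $|E(l+1)-E(l)|\le1/K$. Suppose that the words $\Omega_0,\dots,\Omega_{K-1}$ have lengths $l,\dots,l+K-1$ and differ only in one factor, whose length is at least $K$. Their weights $p_k$ agree up to an error exponentially small in $K$. Hence
\begin{equation}\label{avg}
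\frac1K\sum_ie(\Omega_i)=E(l)+O(1/K).
\end{equation}
Applying \eqref{mart} and \eqref{avg} to the words $V_{l+i}V_{l'-l}$ gives
\begin{equation}\label{mono}
E(l')\ge E(l)-O(1/K)\qquad(K\le l\le l').
\end{equation}

\begin{lemma}\label{window}
For $0\le s\le n$ and $1\le p\le n/3$,
$$\|x_{V_sV_p}-x_{V_s}\otimes1\|^2\le C\bigl(E(s+n+K)-E(s+n-p-3K)\bigr)+O(1/K).$$
\end{lemma}

\begin{proof}
Put $\vartheta^2=E(s+n+K)-E(s+n-p-3K)+C/K$, with $C$ so large that $\vartheta^2\ge1/K$. We first claim that
\begin{equation}\label{tail}
\|x_{V_sV_n}-\iota(x_{V_sV_j})\|\le C\vartheta\qquad(n-p-K\le j<n).
\end{equation}
The summand $V_n$ carries a fraction at least $c$ of $V_jV_{n-j}$. So the left side is at most $C\|x_{V_sV_jV_{n-j}}-x_{V_sV_j}\otimes1\|$. Up to $O(1/n)$, this norm is the distance from $x_{V_sV_jV_{n-j}}$ to $\End(X\otimes V_sV_j)\otimes1$.

Take $a,b\in[K,2K)$ and put $\Omega=V_sV_{j-a}$. Using $\iota(x_\Omega)\otimes1$ as a comparison point and $V_j\subset V_{j-a}V_a$, we bound that distance by $C\|x_{\Omega V_aV_{n-j}}-x_\Omega\otimes1\|$. By \eqref{mart},
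$$\|x_{\Omega V_aV_{n-j}}-x_\Omega\otimes1\|^2\le e(\Omega V_aV_{n-j}V_b)-e(\Omega)+O(1/n).$$
Averaging over $b$ and then over $a$, and using \eqref{avg} and \eqref{mono}, we obtain \eqref{tail}.

We take levels with respect to $U=X\otimes V_s$. The case $j=n-p-1$ of \eqref{tail} gives $\|\Pi_{[n-p,n]}x_{V_sV_n}\|\le C\vartheta$. By naturality $x_{V_sV_n}$ commutes with $\End(V_n)$, so Lemma \ref{flip} gives $\|\Pi_{[1,p]}x_{V_sV_n}\|\le C\vartheta$. Using \eqref{tail} again, together with (c), we get
\begin{equation}\label{low}
\|\Pi_{[1,p]}x_{V_sV_{n-2k}}\|\le C\vartheta\qquad(0\le2k\le K).
\end{equation}

Let $u_k\colon V_{n-2k}\to V_pV_{n-p}$ be the Temperley--Lieb isometry, let $p_k=p_k(V_pV_{n-p})$, and put
$$\Phi_k(z)=p_k^{-1}(\id\otimes\tr_{V_{n-p}})(u_kzu_k^*).$$
This map is unital, completely positive and trace preserving, so it does not increase $\|\cdot\|$. It also preserves levels. Taking the partial trace of $x_{V_sV_pV_{n-p}}$ gives
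$$x_{V_sV_p}=\sum_kp_k\Phi_k(x_{V_sV_{n-2k}})+O(1/n).$$
The terms with $2k>K$ have negligible total weight. Thus \eqref{low} gives $\|\Pi_{[1,p]}x_{V_sV_p}\|\le C\vartheta$. Since $\Pi_0x_{V_sV_p}=x_{V_s}\otimes1+O(1/n)$, the lemma follows.
\end{proof}

\begin{lemma}\label{first}
We have $\|x_{V_1}-\Pi_0x_{V_1}\|^2\le C/\log n$.
\end{lemma}

\begin{proof}
Put $D=E(n+K)-E(n-4K)$. Lemma \ref{window} with $s=0$ and $p=1$ bounds the left side by $CD+O(1/K)$.

Next let $10K\le t\le n/4$. Apply Lemma \ref{window} with $p=t+K$, and average over $s\in[n-t,n-t+K)$. By \eqref{mart} and \eqref{avg}, the average of the left side is $E(n+K)-E(n-t)+O(1/K)$. With \eqref{mono} this gives
$$D\le C\bigl(E(2n-t+2K)-E(2n-2t-4K)\bigr)+O(1/K).$$
For $t=10K\cdot4^i$ the intervals $[2n-2t-4K,\,2n-t+2K]$ are disjoint, and at least $c\log n$ values of $i$ are allowed. Summing over them, and using \eqref{mono} and $0\le E\le1$, we get $D\le C/\log n$.
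\end{proof}

\begin{proposition}\label{folner}
There is a $\gamma\le C/\sqrt{\log n}$ with $\NN(2\gamma)\ge\frac12\delta^{-12n}$.
\end{proposition}

\begin{proof}
A bimodule $B$ defines the probability measure
$$Y\longmapsto\dim\Hom(Y,B)\,d(Y)/d(B)$$
on irreducible bimodules. Let $\mu$ be the average of these measures for $B=V_{4n+2i}$, $0\le i<n$. It is supported on the summands of $X^{6n}$ in $\CC$.

For irreducible $Y\in\CC$ and an irreducible $M$-$N$ bimodule $Z$, put $m_{YZ}=\dim\Hom(Y,X\otimes Z)$ and
$$F(Y,Z)=\mu(Y)\frac{m_{YZ}\,d(Z)}{\delta\,d(Y)},\qquad F'(Y,Z)=\mu'(Z)\frac{m_{YZ}\,d(Y)}{\delta\,d(Z)},$$
where $\mu'(Z)=\sum_YF(Y,Z)$. Both $F$ and $F'$ are probability measures.

Choose the natural family $f$ for which $f_Z$ acts on the $Y$-isotypic part of $X\otimes Z$ by the sign $g(Y,Z)$ of $F(Y,Z)-F'(Y,Z)$. The element $x_{V_1}\in\End(X\otimes\bar X)$ has normalized trace $\sum gF'$. Its value on the range of the Jones projection, whose trace is $\delta^{-2}$, is $\sum gF$. By Lemma \ref{first},
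$$\gamma:=\sum|F-F'|\le\delta\,\|x_{V_1}-\Pi_0x_{V_1}\|\le C/\sqrt{\log n}.$$
It follows that
$$\delta^{-1}\sum m_{YZ}\sqrt{\mu(Y)\mu'(Z)}=\sum\sqrt{FF'}\ge1-\gamma/2 .$$
By the Cauchy--Schwarz inequality, the unit vector $\xi=\sum_Y\sqrt{\mu(Y)}\,[Y]$ satisfies $\langle\xi,\Delta\xi\rangle\ge1-\gamma$. So the spectral measure of $\Delta$ in $\xi$ gives mass at least $1/2$ to $[1-2\gamma,1]$. As an element of the fusion algebra, $\xi$ has operator norm at most $\sum_{\mu(Y)>0}d(Y)\le\delta^{6n}$. Therefore
\[
\tfrac12\le\tau\bigl(\xi^*\chi_{[1-2\gamma,1]}(\Delta)\,\xi\bigr)\le\delta^{12n}\NN(2\gamma).\qedhere
\]
\end{proof}

\section{Eigenvalues near the Perron--Frobenius eigenvalue}

We show that one spectral value slightly below $1$ makes $\NN$ grow by an exponential factor at each scale.

Write $W_j=V_{2j}\in\CC$. Let $Z$ be as in Theorem \ref{ny}, and let $z\in\Hom(1,Z)$ be a unit vector. Put
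$$\varphi_z[Y]=(1_Y\otimes z^*)\,c_Y^{-1}\,(z\otimes1_Y)\in\End(Y).$$
This is natural in $Y$. For irreducible $Y$ it is the scalar $\varphi_z(Y)=\langle z,\pi([Y])z\rangle/d(Y)$, with the loop defining $\pi$ oriented accordingly. Clearly $\varphi_{z\otimes z'}(Y)=\varphi_z(Y)\varphi_{z'}(Y)$.

In the fusion algebra $[W_j]/d(W_j)=w_j(\Delta)$ for a polynomial $w_j$. If $\delta\sqrt x=2\cosh v$, then
$$w_j(x)=\frac{\sinh((2j+1)v)}{[2j+1]\,\sinh v}.$$
For $j\ge1$ and $v$ in a compact subset of $(0,\infty)$, the logarithmic derivative in $v$ is $\asymp j$. So there are constants $\eps_0,c_1,C_1$ with
\begin{equation}\label{sph}
e^{-C_1(1-x)j}\le w_j(x)\le e^{-c_1(1-x)j}\qquad(1-\eps_0\le x\le1).
\end{equation}

\begin{proposition}\label{growth}
There are constants $\eps_1>0$ and $C_2>1$ with the following property. Let $0<\eps\le\eps_1$, and let $n$ be sufficiently large in terms of $\eps$ and $I$. If the spectrum of $\Delta$ on $\ell^2(\Irr\CC)$ meets $[1-\eps,1)$, then
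$$\NN(C_2\eps)\ge q^{n/10}\,\NN(\eps).$$
\end{proposition}

\begin{proof}
Put $\Lambda=28C_1/c_1$, $C_2=7C_1\Lambda$ (we may assume $C_1\ge1$), $t=\lfloor n/8\rfloor$ and $T=W_t$. The bimodules $W_j$ with $j\le2t$ are irreducible and mutually inequivalent.

\emph{Step 1: two vectors.} Let $A$ be the object that gives the regular representation. Let $a\in\Hom(1,A)$ be the normalization of $\chi_{[1-\eps,1]}(\Delta)[1]$, which is nonzero by hypothesis. Then
\begin{equation}\label{A}
\sum_{Y\in\Irr\CC}d(Y)^2|\varphi_a(Y)|^2=\frac1{\NN(\eps)},\qquad \varphi_a(W_j)\ge e^{-C_1\eps j}\quad(j\le2t).
\end{equation}

Let $\lambda\in[1-\eps,1)$ be in the spectrum. Choose a unit vector $b_0\in\Hom(1,A)$ whose spectral measure lies in $\{x\mid\frac12(1-\lambda)\le1-x\le2(1-\lambda)\}$. Choose an integer $m$ with $\Lambda\eps\le m(1-\lambda)\le2\Lambda\eps$, and put $B=A^{\otimes m}$ and $b=b_0^{\otimes m}$. By \eqref{sph},
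\begin{equation}\label{B}
e^{-4C_1\Lambda\eps j}\le\varphi_b(W_j)\le e^{-14C_1\eps j}\qquad(j\le2t).
\end{equation}

\emph{Step 2: removing the small constituents.} Consider the isometry
$$\beta=c_T(1_T\otimes b)\colon T\to B\otimes T.$$
Bending the outgoing $T$ gives $\hat\beta\colon T\otimes T\to B$. The decomposition $T\otimes T=\bigoplus_{i=0}^{2t}W_i$ gives an orthogonal decomposition $\beta=\sum\beta_i$. Put $\beta'=\sum_{i>t}\beta_i$. We claim that
\begin{equation}\label{small}
\|\beta-\beta'\|^2\le Ct\,e^{-14C_1\eps t}.
\end{equation}

Fix $i\le t$ and put $k=2t-i$. Let $u\colon V_i\otimes V_i\to T\otimes T$ insert $k$ nested cups, and let $v\colon V_k\otimes V_k\to T\otimes T$ insert $i$ nested cups. By (b),
$$d(T)\|\beta_i\|^2\le Cq^{-k}\Tr(u^*\hat\beta^*\hat\beta u).$$
In the last diagram the $B$-string runs from $b$ to $b^*$ across two copies of $T$. A quarter turn therefore identifies it with $\Tr(v^*\varphi_b[T\otimes T]\,v)$. The range of $v$ lies in $\bigoplus_{l\le k}W_l$, and $\|v\|_\infty^2\le[i+1]$. Since $d(T)\asymp q^{i+k}$, we obtain from \eqref{B}
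$$\|\beta_i\|^2\le C\sum_{l\le k}\varphi_b(W_l)\,q^{2l-2k}\le Ce^{-14C_1\eps k},$$
provided that $\eps_1$ is small. As $k\ge t$, this proves \eqref{small}.

Let $\rho=(\id\otimes\tr_T)(\beta'\beta'^*)\in\End(B)$. The operator $\hat\beta^*\hat\beta/d(T)$ is positive, has trace $1$, and is a scalar on each $W_i$. That scalar is thus at most $1/d(W_i)$. Hence
\begin{equation}\label{rho}
\|\rho\|_\infty\le1/d(W_t)\le Cq^{-2t}.
\end{equation}

\emph{Step 3: a square summable matrix coefficient.} For $\omega\colon T\to B\otimes T$, define a vector in $\Hom(1,A\otimes B)$ by
$$\zeta(\omega)=(\tr_T\otimes\id)\Bigl(\bigl(c_T^{-1}(a\otimes1_T)\otimes1_B\bigr)\circ c_T^{-1}\omega\Bigr).$$
Then $\|\zeta(\omega)\|\le\|\omega\|$ and $\zeta(\beta)=d(T)^{-1}(\pi([T])a)\otimes b$. For irreducible $Y$ put
$$h(Y)=\langle a\otimes b,\pi([Y])\zeta(\beta')\rangle/d(Y).$$
We claim that
\begin{equation}\label{l2}
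\sum_Yd(Y)^2|h(Y)|^2\le\|\rho\|_\infty/\NN(\eps).
\end{equation}

In the diagram for $h(Y)$, both the $A$-string and the $B$-string cross $T\otimes Y$. Thus
$$h(Y)=\tr\bigl(\varphi_a[T\otimes Y]\,R_Y\bigr),\qquad R_Y=(1\otimes b^*)\,c_{T\otimes Y}^{-1}\,(\beta'\otimes1_Y).$$
Let $R_{YY'}$ be the matrix of $R_Y$ on $\Hom(Y',T\otimes Y)$, for $Y'$ irreducible. Since $|\tr x|\le\|x\|$,
\begin{equation}\label{cs}
\sum_Yd(Y)^2|h(Y)|^2\le\frac1{d(T)}\sum_{Y'}d(Y')\,|\varphi_a(Y')|^2\sum_Yd(Y)\,\|R_{YY'}\|_{\rm HS}^2 .
\end{equation}

An entry of $R_{YY'}$ is a theta graph with edges $T$, $Y$, $Y'$, together with a $B$-string that leaves the edge $T$, crosses $T$ and $Y$, and ends at $b^*$. By naturality of the half-braiding we may slide this string over a vertex, after which it crosses only $Y'$. So, under Frobenius reciprocity, $R_{YY'}$ is the transpose of the matrix on $\Hom(Y,T\otimes Y')$ of
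$$R'=(1_T\otimes y^*)(\check\beta\otimes1_{Y'}).$$
Here $\check\beta\colon T\to T\otimes B$ is the rotation of $\beta'$, and $y=c_{Y'}(1\otimes b)$ is an isometry. Closing the $T$-strings of $\check\beta\check\beta^*$ gives $d(T)\rho$. Therefore
$$\sum_Yd(Y)\|R_{YY'}\|_{\rm HS}^2=\Tr(R'R'^*)=d(T)\Tr\bigl(y^*(\rho\otimes1)y\bigr)\le d(T)\,d(Y')\,\|\rho\|_\infty .$$
Together with \eqref{cs} and \eqref{A}, this proves \eqref{l2}.

By the Cauchy--Schwarz inequality, \eqref{l2} gives
\begin{equation}\label{coef}
|\langle a\otimes b,g(\pi(\Delta))\zeta(\beta')\rangle|^2\le\tau(|g|^2(\Delta))\,\|\rho\|_\infty/\NN(\eps)
\end{equation}
for every polynomial $g$. Hence it holds for every continuous $g$ on $[-1+2\delta^{-2},1]$. This interval contains the spectrum of $\pi(\Delta)$, because $\delta^2\Delta=1+[W_1]$.

\emph{Step 4: conclusion.} Put $s=\lfloor t/\Lambda\rfloor$. The element $\Delta^s$ is a convex combination of the $[W_l]/d(W_l)$ with $l\le s$. By \eqref{A} and \eqref{B},
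$$\langle a\otimes b,\pi(\Delta)^s\zeta(\beta)\rangle\ge e^{-C_1\eps(t+s)}e^{-4C_1\Lambda\eps s}\ge e^{-6C_1\eps t}.$$
By \eqref{small}, replacing $\beta$ by $\beta'$ changes the left side by $O(\sqrt t\,e^{-7C_1\eps t})$.

Let $g(x)=x^s-(1-C_2\eps)^s$ on $[1-C_2\eps,1]$, and $g(x)=0$ elsewhere. For small $\eps_1$ we have $|x^s-g(x)|\le(1-C_2\eps)^s\le Ce^{-7C_1\eps t}$ on $[-1+2\delta^{-2},1]$. Also $\tau(|g|^2(\Delta))\le\NN(C_2\eps)$. For large $n$, \eqref{coef} and \eqref{rho} now give
$$\tfrac14e^{-12C_1\eps t}\le Cq^{-2t}\,\NN(C_2\eps)/\NN(\eps).$$
The proposition follows once $12C_1\eps_1\le\frac12\log q_0$ and $n$ is large.
\end{proof}

\begin{theorem}\label{gap}
There are $\eps>0$ and $n_1$, depending only on $I$, with the following property. If $n\ge n_1$, then the subfactor has finite depth and $\Delta$ has no eigenvalue in $[1-\eps,1)$.
\end{theorem}

\begin{proof}
Choose $r$ with $q_0^{r/10}>2I^6$, and put $\eps=\eps_1C_2^{-r}$. For large $n$, Proposition \ref{folner} gives $\NN(\eps)\ge\frac12I^{-6n}$. If the spectrum of $\Delta$ met $[1-\eps,1)$, then $r$ applications of Proposition \ref{growth} would give $\NN(\eps_1)>1$, which is impossible.

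So the spectrum misses $[1-\eps,1)$. Since $\NN(\eps)>0$, there is a nonzero $\xi\in\ell^2(\Irr\CC)$ with $\Delta\xi=\xi$. We have
$$0=\langle\xi,(1-\Delta)\xi\rangle=\frac12\sum_{Y,Y'}\Delta_{YY'}\,d(Y)d(Y')\left|\frac{\xi(Y)}{d(Y)}-\frac{\xi(Y')}{d(Y')}\right|^2 .$$
Thus $\xi$ is a multiple of $d$, and $\sum d(Y)^2<\infty$. As $d(Y)\ge1$, the set $\Irr\CC$ is finite.
\end{proof}

\section{Galois conjugates of the index and supertransitivity}

Let $G_m=\Gal(\Q^{\rm ab}/\Q(\zeta_m))$, with its Haar probability measure. If $\theta$ is a root of unity of order $e$, then
\begin{equation}\label{ram}
\Bigl|\int_{G_m}\sigma(\theta)\,d\sigma\Bigr|\le\frac1{\phi(e/\gcd(e,m))},
\end{equation}
where $\phi$ is Euler's function. Indeed, the integral is a product over the prime powers $p^k$ exactly dividing $e$. The factor has absolute value at most $1/\phi(p^k)$ if $p\nmid m$, and absolute value $1$ if $p^k\mid m$. It vanishes in the remaining case. For fixed $m$, the bound \eqref{ram} tends to $0$ as $e\to\infty$.

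The next proposition is an equidistribution argument in the spirit of \cite{Bi}.

\begin{proposition}\label{finite}
Given $I$ and $\eps>0$, there are only finitely many cyclotomic integers $\alpha\in(4,I]$ all of whose other conjugates lie in $[0,(1-\eps)\alpha]$.
\end{proposition}

\begin{proof}
Suppose that $\alpha_1,\alpha_2,\dots$ are distinct such numbers. Their conjugates are bounded, so their degrees tend to infinity. By Theorem \ref{lox} we may assume that $\alpha_i$ is the sum of the coordinates of a torsion point $z_i\in\mathbb T^L$, with $L$ fixed. Passing to a subsequence, we may also assume that for each $k\in\Z^L$ the order of the root of unity $z_i^k$ is either bounded or tends to infinity.

The $k$ of the first kind form a subgroup $H\subset\Z^L$. It is finitely generated, so there is an $m$ with $z_i^{mk}=1$ for all $k\in H$ and all $i$. Consider the distribution of $\sigma(z_i)/z_i$ for $\sigma\in G_m$. Its Fourier coefficients equal $1$ on $H$, and tend to $0$ off $H$ by \eqref{ram}. It therefore converges to the Haar measure of the annihilator of $H$, which gives positive mass to every neighborhood of the identity.

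It follows that the set of $\sigma\in G_m$ with $|\sigma(\alpha_i)-\alpha_i|<4\eps$ has measure bounded away from $0$ for large $i$. By hypothesis every such $\sigma$ fixes $\alpha_i$. But the stabilizer of $\alpha_i$ in $G_m$ has measure at most $\phi(m)/[\Q(\alpha_i):\Q]$, which tends to $0$.
\end{proof}

\begin{proposition}\label{fixed}
The finite depth subfactors of a given index $\alpha>4$ have bounded supertransitivity.
\end{proposition}

\begin{proof}
By Theorem \ref{cyc} we may assume that $\alpha\in\Q(\zeta_m)$. Take an irreducible finite depth subfactor of index $\alpha$, with $n$ as before, and put $W=V_2$. The dimensions of the simple objects of $\CC$ form the Perron--Frobenius eigenvector of the integer matrix $\alpha\Delta$, normalized by $d(1)=1$. So they lie in $\Q(\alpha)$. By Theorem \ref{ns},
$$\nu_r(W)=\int\theta^r\,d\mu(\theta),$$
where $\mu$ is a positive measure on the roots of unity. Its total mass is $\alpha-1$, and the masses of its atoms lie in $\Q(\alpha)$.

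For $1\le r<n$, the space $\Hom(1,W^{\otimes r})$ has a basis indexed by the Temperley--Lieb diagrams on $r$ consecutive pairs of points in which no pair is capped. The rotation permutes this basis. A fixed diagram contains a cap between two adjacent points, and hence all its rotations. So it is the diagram that joins each pair to its two neighbors. Thus
\begin{equation}\label{ind}
\nu_1(W)=0,\qquad \nu_r(W)=1\quad(2\le r<n).
\end{equation}
These numbers are rational, and $G_m$ fixes the masses of the atoms. We may therefore replace $\mu$ by its average over $G_m$ without changing its Fourier coefficients for $|r|<n$.

Suppose that $n$ is unbounded, and let $\mu_i$ be the resulting $G_m$-invariant measures. Passing to a subsequence, we may assume that $\mu_i(\{\theta\})$ converges for every root of unity $\theta$. The limits define an atomic measure $\mu_\infty$ of mass at most $\alpha-1$. Fix $r\ne0$. By \eqref{ram}, the roots of unity of order greater than $e$ contribute to the $r$-th Fourier coefficient of $\mu_i$ an amount that tends to $0$ as $e\to\infty$, uniformly in $i$. Hence the $r$-th coefficient of $\mu_i$ converges to that of $\mu_\infty$.

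Subtract from $\mu_\infty$ the unit mass at $\theta=1$. By \eqref{ind}, the difference has Fourier coefficients $-1$ at $r=\pm1$ and $0$ for $|r|\ge2$. So its density is a nonzero trigonometric polynomial. This is impossible for an atomic measure.
\end{proof}

\begin{theorem}\label{main}
For every $I>4$ there is an $n_0$ such that every $n_0$-supertransitive subfactor with $4<[M:N]\le I$ has principal graph $A_\infty$.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of irreducible subfactors with index in $(4,I]$, none with graph $A_\infty$, for which $n\to\infty$. By Theorem \ref{gap} we may assume that they all have finite depth. Each index $\alpha$ is then a cyclotomic integer. Its other conjugates are eigenvalues of the integer matrix $\alpha\Delta$, so they lie in $[0,(1-\eps)\alpha]$ by Theorem \ref{gap}. By Proposition \ref{finite} only finitely many indices occur. This contradicts Proposition \ref{fixed}.
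\end{proof}

\section{Chains in principal graphs}

A \emph{chain of length $L$} in a graph is a path of $L$ distinct vertices, each of valence two. Edges are counted with multiplicity.

\begin{theorem}\label{chain}
For every $I>4$ there is an $L$ with the following property. If the principal graph of an irreducible subfactor with $4<[M:N]\le I$ contains a chain of length $L$, then it is $A_\infty$.
\end{theorem}

\begin{proof}
Suppose that the principal graph $\Gamma$ is not $A_\infty$. Then $2\le n\le n_0$ by Theorem \ref{main}. Let $\Gamma'$ be the truncation of $\Gamma$ at depth $R=n_0+9$. We claim that $\|\Gamma'\|>2$.

If $\Gamma'=\Gamma$, its norm is $\delta>2$. Otherwise $\Gamma'$ has a univalent root, a branch point at depth $n-1$, and a vertex at depth $R$. If $\|\Gamma'\|\le2$, Theorem \ref{norms} shows that $\Gamma'$ is of type $D$ or affine $D$, rooted at a tip of a fork. Then $X\otimes\bar X=1\oplus g\oplus V$, where $g$ is univalent and $V$ is bivalent. It follows that $d(g)=1$, so $g$ gives an intermediate subfactor of index $2$ over $N$. Accordingly $X=X_1\otimes X_2$, with
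$$X_1\bar X_1=1\oplus g,\qquad \bar X_1X_1=1\oplus g',\qquad X_2\bar X_2=1\oplus Y,$$
and $d(Y)=\delta^2/2-1>1$. Then $V=X_1Y\bar X_1$, and
$$V\otimes X=X_1YX_2\oplus X_1Yg'X_2 .$$
The bimodule $YX_2$ contains $X_2$ properly, so $V\otimes X$ has at least three irreducible summands. This contradicts the bivalence of $V$ and proves the claim.

The valences of $\Gamma$ are at most $I$, so there are only finitely many possibilities for the rooted graph $\Gamma'$. Each has norm greater than $2$. Hence there is a $k$, depending only on $I$, such that $\Gamma'$ has more than $4^k$ closed walks of length $2k$ at the root. Thus $\dim\End(X^k)>4^k$.

Now suppose that $\Gamma$ contains a chain of length $2k+4$, and let $Y_0$ be an even vertex in its middle. The algebra $\End(X^k)$ embeds in $\End(Y_0\otimes X^k)$. The dimension of the latter is the number of closed walks of length $2k$ at $Y_0$, namely $\binom{2k}{k}\le4^k$. This is a contradiction, so $L=2k+4$ has the required property.
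\end{proof}

\begin{corollary}
For every $v$ there is an $L$ such that no finite graph of norm greater than $2$, with valences at most $v$ and a chain of length $L$, is the principal graph of an irreducible subfactor. In particular, among the subdivisions of a fixed finite graph, only finitely many of norm greater than $2$ are principal graphs of irreducible subfactors.
\end{corollary}

\begin{proof}
The index of such a subfactor is the square of the norm, so it lies in $(4,v^2]$, and Theorem \ref{chain} applies. The subdivisions of a fixed graph have bounded valence, and only finitely many of them have no chain of length $L$.
\end{proof}

The upper bound on the index was used in the estimate $\|S\|_\infty\le C$, in the constants of Sections 3 and 4, and in both propositions of Section 5. Our arguments do not remove it. The negative answer to Jones's question in its index-free form therefore remains a conjecture.

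\begin{conjecture}
The number $n_0$ in Theorem \ref{main} can be chosen independently of $I$.
\end{conjecture}

\end{document}
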